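\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}{Fact}
\newtheorem{defn}{Definition}

\newcommand{\F}{\mathbb{F}_q}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{An inverse theorem for unions of lines over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that hyperplanes and projections of quadrics are the only reasons why a large set of lines in $\F^n$, $n\geq 3$, can fail to cover almost every point. More generally, they are the only reasons why a bounded function can have the wrong average on many lines. The theorem accounts for all but $O(q^{2n-4})$ lines when $q$ is prime, and for all but $O(q^{2n-7/2})$ lines in general. Both bounds are optimal for $n=3$. This identifies all obstructions to the conjecture of Lund, Saraf and Wolf on unions of lines, and proves a corrected form of it in every dimension and characteristic.
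\end{abstract}

\section{Introduction}

Let $q$ be a power of a prime $p$, and let $f:\F^n\to[0,1]$. We write $\E_Xf$ for the average of $f$ over a set $X$, and $\E f$ for its average over the whole space. A line $\ell$ is \textit{$\delta$-biased} if $|\E_\ell f-\E f|>\delta$.

The points of a random line are pairwise independent. By Chebyshev's inequality, only $O(q^{2n-3})$ of the roughly $q^{2n-2}$ lines are $\delta$-biased, for any fixed $\delta$. This estimate is a form of the expander mixing lemma for points and lines \cite{Haemers}, and it is the basic reason that lines make good samplers. It cannot be improved, since $f$ might be the indicator of $q/2$ parallel hyperplanes. Sharp discrepancy bounds of this kind are now known in further ranges \cite{LundZhang}.

In this paper we answer the corresponding inverse question: which functions have many biased lines? Besides hyperplanes there is exactly one other source of bias, and it comes from quadrics. Over a prime field, removing these two sources improves Chebyshev's bound by a full factor of $q$.

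Throughout, $n\geq3$ is fixed and asymptotic notation refers to $q\to\infty$. We put
$$\rho=\text{the largest power of $p$ that is at most }\sqrt q.$$
Thus $\rho=1$ if $q$ is prime, $\rho=\sqrt q$ if $q$ is a square, and $p\rho^2\geq q$ in all cases.

\subsection{Unions of lines: Background and our results}

Write $P(L)$ for the union of a set $L$ of lines. Wolff \cite{Wolff} proved that $q^2$ lines in $\F^3$, with $O(q)$ in each plane, cover $\Omega(q^{5/2})$ points. For prime $q$, Ellenberg and Hablicsek \cite{EH} raised this to $\Omega(q^3)$. Oberlin \cite{Oberlin} proved bounds in higher dimensions. For a set with a line in every direction, Dvir \cite{Dvir} proved that $|P(L)|=\Omega(q^n)$, and Bukh and Chao \cite{BC} found the sharp constant $2^{1-n}$.

Lund, Saraf and Wolf \cite{LSW} asked when $P(L)$ must be almost everything. Their Conjecture 1.4 says that $\Omega(q^3)$ lines in $\F^3$ cover $(1-o(1))q^3$ points if each plane contains fewer than $\alpha(q)$ of them, for a given function $\alpha(q)=\omega(q)$. Their Conjecture 1.5 predicts this, with error term $O(q^{5/2})$, for as few as $q^{5/2+\epsilon}$ lines with at most $q^{3/2}/2$ in each plane. They were led to these conjectures by the Nikodym problem; see \cite{Tao,HPVZ,ChaoYu} for later work on that problem. Note that if $|P(L)|<(1-\delta)q^n$, then every line of $L$ is $\delta$-biased for the indicator of $P(L)$.

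Both conjectures need one more hypothesis, because of the following sets.

\begin{defn}[quadric shadow]
Let $A,B\in\F[x_1,\dots,x_n]$ with $\deg A\leq2$, $\deg B\leq1$ and $B\neq0$, and suppose that $w^2+Bw+A$ is absolutely irreducible. The set
$$\{x\in\F^n \mid w^2+B(x)w+A(x)=0\text{ for some }w\in\F\}$$
is a \emph{quadric shadow}.
\end{defn}

A shadow is the image of a quadric in $\F^{n+1}$ under a projection that is two-to-one almost everywhere, so it has $(1/2+o(1))q^n$ points. For odd $q$, it is the set on which $B^2-4A$ is a square. A shadow contains the image of every line on the quadric. In $\F^3$ this gives $\Omega(q^3)$ lines, $O(q)$ in each plane, that miss half of the space (Proposition \ref{pr:quadric}).

Our main theorem says that there is nothing else.

\begin{theorem}\label{th:main}
For every $n\geq3$ and $\delta>0$ there is a constant $C$ with the following property. For every prime power $q$ and every $f:\F^n\to[0,1]$, there is a family $\mathcal F$, consisting of $\F^n$, at most $Cq$ hyperplanes and at most $C$ quadric shadows, such that all but at most $C\rho q^{2n-4}$ lines $\ell$ satisfy
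$$\ell\subseteq X\quad\text{and}\quad|\E_\ell f-\E_Xf|\leq\delta\qquad\text{for some }X\in\mathcal F.$$
\end{theorem}

In particular, suppose that $|\E_Xf-\E f|\leq\delta$ for every hyperplane and every shadow $X$. Then a random line is $2\delta$-biased with probability $O(q^{-2})$ if $q$ is prime, and $O(q^{-3/2})$ in general. Chebyshev's inequality gives $O(q^{-1})$.

Taking $f$ to be the indicator of $P(L)$ and $\delta=\epsilon/2$, we obtain a description of all sets of lines whose union is not almost everything.

\begin{corollary}\label{co:structure}
For every $n\geq3$ and $\epsilon>0$ there is a constant $C$ with the following property. If $L$ is a set of lines in $\F^n$ and $|P(L)|\leq(1-\epsilon)q^n$, then all but $C\rho q^{2n-4}$ lines of $L$ lie in one of at most $Cq$ hyperplanes or one of at most $C$ quadric shadows. Each of these sets has at least a $1-\epsilon$ fraction of its points in $P(L)$.
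\end{corollary}

\begin{corollary}\label{co:LSW}
Let $L$ be a set of $\omega(\rho q^{2n-4})$ lines in $\F^n$. If each hyperplane contains $o(|L|/q)$ lines of $L$ and each quadric shadow contains $o(|L|)$ lines of $L$, then $|P(L)|=(1-o(1))q^n$.
\end{corollary}

Once shadows are excluded, this proves Conjecture 1.4 of \cite{LSW} for every $\alpha(q)=o(q^2)$; unions of planes show that this restriction on $\alpha$ is needed. It also covers the whole range of their Conjecture 1.5, although we do not obtain the error term $O(q^{5/2})$. In $\F^3$ the threshold $\rho q^2$ is $q^2$ for prime $q$ and $q^{5/2}$ for square $q$. Both thresholds are optimal (Proposition \ref{pr:sharp}). We do not know the optimal threshold for the remaining $q$.

Theorem \ref{th:main} is proved in Section \ref{sec:complexes}.

\subsection{Lines on hypersurfaces: Background and our results}

The first step of the proof places the biased lines on a hypersurface of degree $O(q)$. Following Guth and Katz \cite{GK}, one would next apply the Cayley--Salmon theorem, which bounds the number of lines on a non-ruled surface of degree $d$ by $O(d^2)$. That theorem holds for $d<p$ \cite{Kollar}, but it is false in the range we need. Homma and Kim \cite{HK} showed that a smooth surface of degree $d\geq2$ has at most $((d-1)q+1)d$ lines defined over $\F$, and that this is attained for $d=q+1$.

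Here is a general source of such examples. Call an object \textit{rational} if it is defined over $\F$, and write $x^q=(x_0^q,\dots,x_n^q)$. A rational line through a point $x$ of $\PP^n(\overline{\mathbb F}_q)$ also passes through $x^q$. So if $\Psi$ is a form in the Pl\"ucker coordinates of a line, then the hypersurface $\Psi(x\wedge x^q)=0$ contains every rational line at which $\Psi$ vanishes. We show that, apart from hyperplanes, all hypersurfaces of degree $O(q)$ with many rational lines arise in this way.

\begin{theorem}\label{th:hyp}
For every $n\geq3$ and $M\geq1$ there is a constant $K$ with the following property. Let $S\subset\PP^n$ be an irreducible hypersurface over $\overline{\mathbb F}_q$, of degree $d\leq Mq$, that contains at least $K\rho\,dq^{2n-5}$ rational lines and is not a rational hyperplane. Then $d\geq q/K$, there are at least $q^{2n-3}/K$ rational lines on $S$, and $S$ is a component of a hypersurface $\Psi(x\wedge x^q)=0$ with $\deg\Psi\leq K$.
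\end{theorem}

The proof, in Section \ref{sec:hyp}, has three stages. We first show that $S$ has very high contact with its tangent cone at each rational point. We then show that this forces a positive proportion of the rational lines in these cones to lie on $S$. Finally, the cones along a line of $S$ move in a family of bounded degree, which lets us interpolate $\Psi$. The quadric appears afterwards. If the lines of $S$ are biased, then $\Psi(x\wedge x^q)$ must factor, and comparing the degrees of the factors gives $\deg\Psi=2$.

Several ingredients come from earlier work. Lemmas \ref{le:cover} and \ref{le:sample} use the method of multiplicities \cite{SS,DKSS}, with multiplicities that vary from point to point as in \cite{LSW}. Interpolating on a variety instead of in the ambient space is also a known device; see for example \cite{TYZ}. Contact with the line joining $x$ to $x^q$ is the theme of St\"ohr--Voloch theory \cite{SV} and of the study of Frobenius nonclassical hypersurfaces \cite{ADL}. The interpolation of $\Psi$ is in the spirit of the low degree test of Arora and Sudan \cite{AS}.

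\section{Hypersurfaces with many rational lines}\label{sec:hyp}

This section contains the proof of Theorem \ref{th:hyp}, along with the interpolation lemmas needed for Theorem \ref{th:main}.

\subsection{Preliminary results and lemmas}

We work in $\PP^n$ over $k=\overline{\mathbb F}_q$, and irreducible always means irreducible over $k$. Let $\Pi$ be the set of rational points. Sums and averages over a rational line are taken over its $q+1$ rational points. Shadows in $\Pi$ are defined as before, with $A$ and $B$ forms of degrees $2$ and $1$.

For a nonzero form $g$, let $m_g(a)$ be its multiplicity at a point $a$, and let $\ord_\ell g$ be its multiplicity at a general point of a line $\ell$. In affine coordinates centered at $a$, the lowest homogeneous part of $g$ defines the \textit{tangent cone} at $a$. We regard it as a hypersurface of degree $m_g(a)$, possibly non-reduced, in the space $\PP^{n-1}$ of lines through $a$.

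\begin{fact}[Lang--Weil \cite{LW}]\label{fa:LW}
An irreducible projective variety of dimension $r$ and bounded degree has $q^r+O(q^{r-1/2})$ rational points if it is defined over $\F$, and $O(q^{r-1})$ rational points otherwise.
\end{fact}

\begin{lemma}\label{le:bezout}
Let $g,h$ be nonzero forms of degrees $d,D$.
\begin{itemize}
\item[(a)] $\sum_{a\in\Pi}m_g(a)\leq d(q+1)^{n-1}$.
\item[(b)] The sum of $\ord_\ell g$ over all rational lines is $O(dq^{2n-4})$.
\item[(c)] If $g$ and $h$ are coprime, then $O(dDq^{2n-6})$ rational lines lie in $g=h=0$.
\end{itemize}
\end{lemma}

\begin{proof}
The $2\times2$ minors of the matrix with rows $x,x^q$ have degree $q+1$, and their common zero set is $\Pi$. Intersect $g=0$ with $n-1$ general linear combinations of these minors. The intersection is finite, and its multiplicity at $a\in\Pi$ is at least $m_g(a)$ \cite[Section 12.4]{Fulton}. B\'ezout's theorem gives (a).

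The $3\times3$ minors of the matrix with rows $x,x^q,x^{q^2}$ have degree $q^2+q+1$, and their common zero set is the union of the rational lines. Use general linear combinations of them to cut $g=0$, or $g=h=0$, down to a curve. Each line being counted is a component of this curve, with multiplicity at least $\ord_\ell g$ in the first case. This gives (b) and (c).
\end{proof}

\begin{lemma}\label{le:linesum}
If $g$ has degree $d$ and $\ell$ is a rational line, then $\sum_{a\in\ell}m_g(a)\leq d+q\ord_\ell g$.
\end{lemma}

\begin{proof}
Let $j=\ord_\ell g$. Some Hasse derivative of $g$ of order $j$ is nonzero on $\ell$. It has degree $d-j$, and multiplicity at least $m_g(a)-j$ at each of the $q+1$ points $a$.
\end{proof}

The next two lemmas use the same choice of multiplicities. Given a probability measure $\mu$ on $\Pi$, a function $f:\Pi\to[0,1]$, and parameters $0<\eta\leq1/2$ and $R\geq1$, put
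\begin{equation}\label{eq:r}
r(a)=\big\lceil R\big(1+\eta(f(a)-\E_\mu f)\big)\big\rceil .
\end{equation}
For $j\in\{n-1,n\}$ the terms linear in $\eta$ average to zero, so
\begin{equation}\label{eq:moment}
\big(\E_\mu(r+n)^j\big)^{1/j}\leq R\big(1+O(\eta^2+1/R)\big).
\end{equation}
On the other hand,
\begin{equation}\label{eq:gain}
\E_\ell f>\E_\mu f+\delta\quad\text{implies}\quad\sum_{a\in\ell}r(a)>(q+1)R(1+\eta\delta).
\end{equation}
We take $\eta$ to be a small constant and then $R$ to be a large one, so that $\eta\delta$ exceeds the error terms $O(\eta^2+1/R)$ below.

\begin{lemma}\label{le:cover}
For every $\delta>0$ there is an $M$ such that, for every $f:\Pi\to[0,1]$, the $\delta$-biased rational lines lie on a hypersurface of degree at most $Mq$.
\end{lemma}

\begin{proof}
Use \eqref{eq:r} with $\mu$ uniform. Vanishing with multiplicity $r(a)$ at each $a\in\Pi$ imposes at most $\sum_a(r(a)+n)^n/n!$ linear conditions. The forms of degree $D$ have dimension greater than $D^n/n!$, and $|\Pi|\leq(q+1)^n$. By \eqref{eq:moment}, there is a nonzero solution of degree at most $(q+1)R(1+O(\eta^2+1/R))$. By \eqref{eq:gain}, it vanishes on every line with $\E_\ell f>\E f+\delta$. Multiply it by the corresponding form for $1-f$.
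\end{proof}

For the rest of this section, $S$ is defined by an irreducible form $g$ of degree $d\leq Mq$, and the set $\cL$ of rational lines on $S$ is nonempty. We write
$$m=m_g,\qquad \mu(a)=\frac{m(a)}{\sum_{\Pi}m},\qquad |\cL|=\nu dq^{2n-5},\qquad \Delta=d-(q+1)\E_\Pi m.$$
Thus $\Delta$ is the average of $d-\sum_{a\in\ell}m(a)$ over all rational lines. Implied constants may depend on $n$, $M$ and $\delta$.

\begin{lemma}\label{le:sample}
\begin{itemize}
\item[(a)] For every $f:\Pi\to[0,1]$ and $\delta>0$, all but $O(dq^{2n-5})$ lines $\ell\in\cL$ satisfy $|\E_\ell f-\E_\mu f|\leq\delta$.
\item[(b)] $\Delta\leq O(d/\nu)$.
\end{itemize}
\end{lemma}

\begin{proof}
Given positive integers $r(a)$, let
$$D=d+\Big\lceil\Big(\frac1d\sum_{a\in\Pi}m(a)(r(a)+n)^{n-1}\Big)^{1/(n-1)}\Big\rceil .$$
Modulo $g$, the forms of degree $D$ have dimension
$$\sum_{i=0}^{d-1}\binom{D-i+n-1}{n-1}>\frac{d(D-d)^{n-1}}{(n-1)!}.$$
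Let $\mathfrak m_a$ be the maximal ideal of the local ring of $\PP^n$ at $a$. With $r=r(a)$ and $m=m(a)$, the ideal $\mathfrak m_a^{r}+(g)$ has codimension
$$\binom{r+n-1}{n}-\binom{r-m+n-1}{n}\leq\frac{m(r+n)^{n-1}}{(n-1)!},$$
where the second binomial coefficient is zero if $r\leq m$. Hence some form $h$ of degree $D$, not divisible by $g$, lies in all of these ideals. Its restriction to a line of $\cL$ vanishes to order $r(a)$ at each rational point $a$ of that line. By Lemma \ref{le:bezout}(c), only $O(dDq^{2n-6})$ lines of $\cL$ have $\sum_{a\in\ell}r(a)>D$.

For (a), use \eqref{eq:r}. Lemma \ref{le:bezout}(a) and \eqref{eq:moment} give $D\leq(q+1)R(1+O(\eta^2+1/R))$. Now apply \eqref{eq:gain}, and repeat with $1-f$.

For (b), we may assume that $\Delta>0$. Take $r$ to be a constant $R$. Since $\sum_\Pi m\leq(d-\Delta)(q+1)^{n-1}$, we have
$$D\leq Mq+1+(q+1)(R+n)\Big(1-\frac{\Delta}{nd}\Big).$$
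This is less than $(q+1)R$ for some integer $R=O(d/\Delta)$. Every line of $\cL$ is then counted above, so $\nu=O(R)=O(d/\Delta)$.
\end{proof}

\subsection{Tangent cones}

From now on we assume that $\nu\geq K\rho$, where $K$ is large in terms of $n$ and $M$. Implied constants do not depend on $K$. Lemma \ref{le:bezout}(b) gives $\nu=O(q)$, so taking $K$ large also makes $q$ large. By Lemma \ref{le:sample}(b),
\begin{equation}\label{eq:mass}
\sum_{\Pi}m=\Omega(dq^{n-1}).
\end{equation}

\begin{lemma}\label{le:contact}
There is an integer $Q\leq q-1$, with $Q=\Omega(\nu)$ and $\nu Q\geq K(q-1)$, for which the following holds. Let $a$ be a rational point of $S$. In rational affine coordinates centered at $a$, write $g=G_0+G_1+\cdots$, where $G_j$ is homogeneous of degree $m(a)+j$. Then $G_0$ divides $G_j$ for all $j<Q$.
\end{lemma}

\begin{proof}
Expand $g(x+sx^q)=\sum_ig_i(x)s^i$. The form $g_i$ has degree $d+i(q-1)$ and vanishes on every line of $\cL$. If $g\nmid g_i$, then Lemma \ref{le:bezout}(c) gives $\nu=O(M+i)$. So $g$ divides $g_i$ for all $i\leq\kappa$, where $\kappa$ is an integer with $\kappa=\Omega(\nu)$ and $\kappa\geq\rho$. In other words, there is a polynomial $U$ with
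$$g(x+sx^q)\equiv U(x,s)g(x)\pmod{s^{\kappa+1}}.$$
Let $q'$ be the least power of $p$ that exceeds $\kappa$, and let $Q=\min(q',q-1)$. Since $\nu q'\geq K\rho\cdot p\rho\geq Kq$, the stated bounds on $Q$ hold.

Take $a=(1:0:\dots:0)$ and write $m=m(a)$. Substituting $x=(1,tv)$ and dividing by $t^m$, we get
$$\sum_j(1+s)^{d-m-j}G_j(v)t^j\equiv U(1,tv,s)\sum_jG_j(v)t^j\pmod{s^{\kappa+1},\ t^{q-1}}.$$
Setting $t=0$ shows that $U(1,0,s)\equiv(1+s)^{d-m}$. Suppose that $j<q-1$ is least with $G_0\nmid G_j$. Comparing the coefficients of $t^j$ modulo $G_0$ gives $(1+s)^j\equiv1\pmod{s^{\kappa+1}}$. The lowest term of $(1+s)^j-1$ has degree equal to the largest power of $p$ that divides $j$. Hence $q'$ divides $j$, and $j\geq Q$.
\end{proof}

Some partial derivative of $g$ is nonzero, and so coprime to $g$. By Lemma \ref{le:bezout}(c), all but $O(dq^{2n-5})$ lines of $\cL$ have $\ord_\ell g=1$. We call these lines \textit{simple}. Put $T=10(M+1)$. By Lemma \ref{le:linesum}, a simple line has at most $q/10$ rational points with $m(a)>T$.

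\begin{lemma}\label{le:amplify}
We have $\nu=\Omega(q)$, and hence $Q=\Omega(q)$. If $S$ is not a rational hyperplane, then $d\geq Q$.
\end{lemma}

\begin{proof}
Among the rational points with $1\leq m(a)\leq T$, let $\Pi_1$ consist of those whose tangent cone has an irreducible component defined over $\F$, and let $\Pi_0$ consist of the rest. By Fact \ref{fa:LW}, a point of $\Pi_0$ lies on $O(q^{n-3})$ lines of $\cL$. So there are $O(dq^{2n-4})=O(q|\cL|/\nu)$ incidences between $\Pi_0$ and $\cL$. As $\nu$ is large, at least half of the lines of $\cL$ have at least $4/5$ of their points in $\Pi_1$. Lemma \ref{le:sample}(a), applied to the indicator of $\Pi_1$, gives $\mu(\Pi_1)\geq1/2$. By \eqref{eq:mass}, $|\Pi_1|=\Omega(dq^{n-1})$.

Consider the pairs $(a,\ell)$ in which $a\in\Pi_1$ and $\ell$ is a rational line in the tangent cone at $a$. By Fact \ref{fa:LW}, there are $\Omega(dq^{2n-3})$ of them. For each such pair, Lemma \ref{le:contact} shows that $g|_\ell$ vanishes at $a$ to order at least $m(a)+Q$. Hence the number of pairs with $\ell\notin\cL$ is at most
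$$\frac1Q\sum_{\ell\notin\cL}\Big(d-\sum_{a\in\ell}m(a)\Big).$$
The same sum over all rational lines is at most $O(dq^{2n-2}/\nu)$, by Lemma \ref{le:sample}(b). The terms with $\ell\in\cL$ add up to at least $-O(dq^{2n-3})$, by Lemmas \ref{le:linesum} and \ref{le:bezout}(b). So the number of pairs with $\ell\notin\cL$ is
$$O\Big(dq^{2n-3}\Big(\frac{q}{\nu Q}+\frac1Q\Big)\Big)=O(dq^{2n-3}/K).$$
For large $K$, most pairs therefore have $\ell\in\cL$. This gives $(q+1)|\cL|=\Omega(dq^{2n-3})$, so $\nu=\Omega(q)$.

Suppose that $d<Q$. At every rational point $a$ of $S$ we then have $G_0\mid g$, so $g=G_0$ and $S$ is a cone with vertex $a$. It follows that $S$ contains the span of its rational points. This rational subspace contains $\Omega(q^{2n-4})$ rational lines, so it is a hyperplane, and it equals $S$.
\end{proof}

\subsection{Proof of Theorem \ref{th:hyp}}

Suppose that $S$ is not a rational hyperplane. By Lemma \ref{le:amplify}, both $d$ and $Q$ are $\Theta(q)$, and $|\cL|=\Theta(q^{2n-3})$. It remains to find $\Psi$.

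Let $V$ be the space of forms of degree $b$ in the Pl\"ucker coordinates, modulo the Pl\"ucker relations. Then $\dim V=\Omega(b^{2n-2})$. We will choose the constant $b$ at the end, and implied constants do not depend on it.

For each simple line $\ell$, fix a rational affine chart with coordinates $(t,z_1,\dots,z_{n-1})$ in which $\ell$ is the $t$-axis. A rational point $a$ of $\ell$ in this chart is \textit{regular} for $\ell$ if $m(a)\leq T$ and the tangent cone at $a$ is smooth at $\ell$. In that case, let $G(a,\ell)$ be the irreducible component of the tangent cone that contains $\ell$. This is a subvariety of the Grassmannian, and vanishing on it imposes $O(b^{n-2})$ linear conditions on $V$.

\begin{lemma}\label{le:local}
A simple line $\ell$ has at least $q/2$ regular points. Vanishing on $G(a,\ell)$ for all of these points $a$ imposes only $O(b^{n-1})$ linear conditions on $V$.
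\end{lemma}

\begin{proof}
Make a general linear change of the coordinates $z$ over $k$. This does not affect the conclusion of Lemma \ref{le:contact}. Now $h(t)=(\partial g/\partial z_1)(t,0)$ is nonzero, and at each regular point we have $(\partial G_0/\partial z_1)(1,0)\neq0$. If the tangent cone at $a$ is singular at $\ell$, then Lemma \ref{le:contact} shows that $h$ vanishes at $a$ to order at least $Q$. There are at most $d/Q=O(1)$ such points, which proves the first claim.

Let $y=(y_1,y')$ be $n-1$ new variables, and put
$$\hat g(t,y)=g\big(t,(t-t^q)y\big).$$
The coefficient of $y^\gamma$ in $\hat g$ has degree at most $d+|\gamma|q$ in $t$. The constant coefficient is zero, and the coefficient of $y_1$ is $c=(t-t^q)h\neq0$. So $\hat g=0$ has a unique solution
$$y_1=\psi(t,y')=\sum_{\gamma\neq0}\psi_\gamma(t)\,y'^{\gamma}\in k(t)[[y']].$$
Solving term by term shows that $c^{2|\gamma|-1}\psi_\gamma$ is a polynomial of degree $O(|\gamma|q)$.

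Let $a\in\F$ be regular, and put $\tau=t-a$. Then $t-t^q=\tau(1-\tau^{q-1})$, and Lemma \ref{le:contact} gives
$$\tau^{-m(a)}\hat g(t,y)\equiv G_0(1,y)\,u(\tau,y)\pmod{\tau^Q}$$
for a polynomial $u$ with $u(0,y)=1$. Let $y_1=\psi^a(y')$ be the power series that solves $G_0(1,y)=0$. It parametrizes $G(a,\ell)$ near $\ell$. By the formal implicit function theorem, $\psi$ lies in $k[[\tau,y']]$, and
\begin{equation}\label{eq:flat}
\psi\equiv\psi^a\pmod{\tau^Q}.
\end{equation}

For $\Psi\in V$, let $\Psi(t,y)$ be its value at the line through $(t,0)$ with direction $(1,y)$. This is a polynomial of degree at most $b$ in $t$. Let $R_\gamma(t)$ be the coefficient of $y'^\gamma$ in $\Psi(t^q,\psi,y')$. For $|\gamma|\leq Tb$, the polynomial $c^{2|\gamma|}R_\gamma$ has degree $O(bq)$. By \eqref{eq:flat} and the identity $t^q=a+\tau^q$, the function $R_\gamma$ is congruent modulo $\tau^Q$ to the coefficient of $y'^\gamma$ in $\Psi(a,\psi^a,y')$. In particular, if $\Psi$ vanishes on $G(a,\ell)$, then $R_\gamma$ vanishes at $a$ to order at least $Q=\Omega(q)$.

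So there is a number $N=O(b)$ such that, if $\Psi$ vanishes on $G(a,\ell)$ for $N$ regular points $a$, then $R_\gamma=0$ for all $|\gamma|\leq Tb$. For every regular $a$, the restriction of $\Psi$ to $G(a,\ell)$ then vanishes at the smooth point $\ell$ to order greater than $Tb$. Since $G(a,\ell)$ is irreducible of degree at most $T$, B\'ezout's theorem shows that this restriction is zero. Thus the conditions from $N$ cones imply all of the others.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:hyp}]
Form a bipartite graph by joining each simple line $\ell$ to the cone $(a,G(a,\ell))$ for each of its regular points $a$. There are $O(q^{2n-3})$ lines, at most $\sum_\Pi m=O(q^n)$ cones, and $\Omega(q^{2n-2})$ edges. Repeatedly deleting vertices of small degree leaves a subgraph with at least half of the edges, in which each line has degree $\Omega(q)$ and each cone has degree $\Omega(q^{n-2})$. We work in this subgraph. Every cone has degree $O(q^{n-2})$, so $\Omega(q^n)$ cones remain.

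Choose lines $\ell_1,\ell_2,\dots$ of the subgraph uniformly and independently. Let $V_i\subseteq V$ consist of the forms that vanish on all cones adjacent to $\ell_1,\dots,\ell_i$. Fix a cone $(a,G)$. We claim that if $V_i|_G\neq0$, then $\dim V_{i+1}|_G<\dim V_i|_G$ with probability $\Omega(1)$.

To see this, take $\Psi\in V_i$ that is nonzero on $G$. It vanishes at $O(bq^{n-3})$ rational lines of $G$. Hence there are $\Omega(q^{2n-3})$ walks
$$(a,G),\quad\ell',\quad(a',G'),\quad\ell''$$
with $\Psi(\ell')\neq0$ and $a'\neq a$. Such a walk is determined by $\ell''$ and $a'$. The point $a'$ lies on the hypersurface $\hat G\subset\PP^n$ swept out by the lines of $G$, which has degree at most $T<d$. By Lemma \ref{le:bezout}(c), only $O(q^{2n-5})$ lines of $\cL$ lie in $\hat G$, and these end $O(q^{2n-4})$ walks. Any other line ends at most $T$ walks. So there are $\Omega(q^{2n-3})$ possible lines $\ell''$. If $\ell_{i+1}$ is one of them, then every form in $V_{i+1}$ vanishes at the corresponding line $\ell'$, while $\Psi$ does not. This proves the claim.

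Since $\dim V|_G=O(b^{n-2})$, Markov's inequality gives an $s=O(b^{n-2})$ such that each cone has $V_s|_G=0$ with probability at least $1/2$. Fix $\ell_1,\dots,\ell_s$ so that this holds for at least half of the cones. By Lemma \ref{le:local}, $V_s$ has codimension $O(b^{2n-3})$ in $V$. If $b$ is a large constant, then $V_s$ contains a form $\Psi\neq0$, and $\Psi$ vanishes at $\Omega(q^{2n-3})$ lines of $\cL$.

On the line spanned by rational vectors $u,u'$, we have
\begin{equation}\label{eq:restrict}
\Psi(x\wedge x^q)=(t^q-t)^{\deg\Psi}\,\Psi(u\wedge u')\qquad\text{for }x=u+tu'.
\end{equation}
So the form $\Psi(x\wedge x^q)$, of degree $b(q+1)$, vanishes on a rational line exactly when $\Psi$ does. For large $q$ it is therefore nonzero, and by Lemma \ref{le:bezout}(c) it is divisible by $g$.
\end{proof}

\section{Line complexes and the union of lines}\label{sec:complexes}

A \textit{complex} is an irreducible hypersurface $\cC$ in the Grassmannian of lines of $\PP^n$. The Pl\"ucker coordinate ring is a unique factorization domain, so $\cC$ is defined by one irreducible form $\Psi$. The \textit{cone} of $\cC$ at a point $x$ is defined by $\Psi(x\wedge v)$, as a form in $v$. For a plane $\pi$, we write $\cC_\pi$ for the set of lines of $\cC$ in $\pi$. For general $\pi$ this is a curve in the dual plane.

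In Section \ref{sec:cones}, we show that the cones of a complex are irreducible unless the complex comes from hyperplanes. In Section \ref{sec:quadric}, we use this to find the quadric. Section \ref{sec:proof} completes the proof of Theorem \ref{th:main}, and Section \ref{sec:examples} gives the examples.

\subsection{The cones of a complex}\label{sec:cones}

\begin{lemma}\label{le:cones}
For every complex $\cC$, one of the following holds.
\begin{itemize}
\item[(i)] For general $x$, the form $\Psi(x\wedge v)$ is irreducible.
\item[(ii)] A general line $\ell\in\cC$ lies in a hyperplane $H(\ell)$ all of whose lines belong to $\cC$. This hyperplane is rational if $\Psi$ and $\ell$ are.
\end{itemize}
\end{lemma}

\begin{proof}
The map $(x,v)\mapsto x\wedge v$ to the Grassmannian is defined outside a set of codimension at least $2$, and it is smooth with irreducible fibers. So $\Psi(x\wedge v)$ is irreducible in $k[x,v]$, and hence in $k(x)[v]$. If the general cone were non-reduced, then all partial derivatives in $v$ would vanish. By symmetry so would those in $x$, and the polynomial would be a $p$th power. Thus the general cone is reduced.

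Let $Z$ be the variety of pairs $(x,G)$, where $x$ is general and $G$ is a component of the cone at $x$. It is a finite cover of an open subset of $\PP^n$. It is irreducible, because the variety of flags $x\in\ell\in\cC$ is. In particular, all components $G$ have the same degree. By Bertini's theorem \cite[Th\'eor\`eme 6.3]{Jouanolou}, the part $Z_\pi$ of $Z$ over a general plane $\pi$ is irreducible. Hence (i) holds as soon as we can select one component over a general point of $\pi$ by a constructible rule, since the selected pairs will be dense in $Z_\pi$. Note that the pencil of lines of $\pi$ through a general point $x$ meets the cone at $x$ transversally.

Suppose first that the components have degree at least $2$. Call two distinct lines of $\cC_\pi$ \textit{linked} if they lie in the same component of the cone at their common point. A linked pair passes through a general point of $\pi$, so the linked pairs form a set of dimension $2$. This set contains a dense open subset of $\Gamma\times\Gamma'$, for some components $\Gamma,\Gamma'$ of $\cC_\pi$. For general $x\in\pi$, any two distinct lines $\ell\in\Gamma$ and $\ell'\in\Gamma'$ through $x$ are then linked. Whether or not $\Gamma=\Gamma'$, it follows that all lines of $\Gamma$ through $x$ lie in one component of the cone. This selects a component, so (i) holds.

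Now suppose that the components are hyperplanes. Let $\ell\in\cC$ be general, and regard the differential of $\Psi$ at $\ell$ as an alternating form $\omega$. For general $x\in\ell$, the component through $\ell$ of the cone at $x$ consists of the lines through $x$ in the hyperplane $H_x=\ker\omega(x,\cdot)$. The linear map $x\mapsto\omega(x,\cdot)$ has rank $1$ or $2$ on $\ell$.

If the rank is $2$, then $H_x$ is defined for all $x\in\ell$, and by continuity all lines through $x$ in $H_x$ belong to $\cC$. Every plane through $\ell$ lies in some $H_x$. So $\cC_\pi$ contains a pencil for general $\pi$. The line of this pencil through a general point selects a component, and (i) holds.

If the rank is $1$, then $H_x=H(\ell)$ does not depend on $x$. Let $x\in\ell$ be general, and let $\ell'$ be a general line through $x$ in $H(\ell)$. Then $(x,\ell')$ is a general flag of $\cC$, and $H(\ell')=H(\ell)$. So all lines of $H(\ell)$ that meet $\ell'$ belong to $\cC$. The lines $\ell'$ sweep out a dense subset of $H(\ell)$, and (ii) follows.
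\end{proof}

We apply such statements only when $\deg\Psi$ is bounded. The conditions involved are constructible in the coefficients of $\Psi$, uniformly in the characteristic. So the exceptions to a ``general'' statement lie in a proper subvariety of bounded degree, and they make up an $O(1/q)$ fraction of the rational points.

\subsection{Finding the quadric}\label{sec:quadric}

\begin{proposition}\label{pr:measure}
Let $S$ satisfy the hypotheses of Theorem \ref{th:hyp}. Then $\mu$ is within $o(1)$, in total variation, of the uniform measure on $\Pi$ or of the uniform measure on a quadric shadow.
\end{proposition}

\begin{proof}
By Theorem \ref{th:hyp}, we can write
$$F=\Psi(x\wedge x^q)=gg',$$
where $\Psi$ has bounded degree $e$. Passing to a factor, we may assume that $\Psi$ defines a complex $\cC$. By \eqref{eq:restrict}, $\cC$ contains the $\Omega(q^{2n-3})$ lines of $\cL$. By Fact \ref{fa:LW}, we may take $\Psi$ to be rational.

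Case (ii) of Lemma \ref{le:cones} cannot occur. Indeed, each rational hyperplane $H(\ell)$ divides $F$, so there are $O(q)$ of them. Each contains $O(q^{2n-5})$ lines of $\cL$ by Lemma \ref{le:bezout}(c), and we would get $|\cL|=O(q^{2n-4})$. Hence there is a hypersurface $W$ of bounded degree outside of which the cones of $\cC$ are irreducible. Call the points of $\Pi\setminus W$ \textit{good}.

\medskip\noindent\textit{Step 1: two classes of points.}
At a good point $a$, the lowest order part of $F(a+v)=\Psi((a+v)\wedge(a+v^q))$ is $\pm\Psi(a\wedge v)$, which is irreducible. So one of $g,g'$ has multiplicity $e$ at $a$, and the other does not vanish there. Let $Y$ and $Y'$ be the sets of good points at which $g$ and $g'$ vanish, respectively. Every rational line of $\cC$ lies in $g=0$ or in $g'=0$. Therefore
\begin{equation}\label{eq:mono}
\text{no rational line of $\cC$ meets both $Y$ and $Y'$.}
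\end{equation}
By Lemma \ref{le:bezout}(a) applied to $F$,
$$\sum_{a\in\Pi\cap W}m(a)\leq e(q+1)^n-e|\Pi\setminus W|=O(q^{n-1}).$$
Together with \eqref{eq:mass}, this shows that $Y$ is nonempty and that $\mu$ is within $O(1/q)$ of the uniform measure on $Y$. If $Y'$ is empty, we are done. Assume that it is not.

\medskip\noindent\textit{Step 2: the complex is quadratic.}
Put $|Y|=\sigma q^n$ and $|Y'|=\sigma'q^n$, so that $\sigma+\sigma'=1+O(1/q)$. Lemma \ref{le:bezout}(a) gives $\deg g'\geq e\sigma'q-O(1)$, and hence $d\leq e\sigma q+O(1)$.

Take $a\in Y$. By Fact \ref{fa:LW}, the cone at $a$ has a smooth rational point $\ell$. Since $g'(a)\neq0$, the line $\ell$ lies on $S$, and smoothness gives $\ord_\ell g=1$. It does not lie in $W$, so all but $O(1)$ of its rational points are in $Y$. Lemma \ref{le:linesum} now gives
$$e(q-O(1))\leq d+q\leq e\sigma q+q+O(1).$$
Thus $e\sigma'\leq1+O(1/q)$. The same argument for $g'$ gives $e\sigma\leq1+O(1/q)$. Adding these inequalities, we find that $e\leq2$.

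If $e=1$, then $F=\omega(x,x^q)$ for a rational alternating form $\omega$. The gradient $\omega(\cdot,x^q)$ of $F$ vanishes on the set $g=g'=0$, which has codimension at most $2$. So $\omega$ has rank $2$, and $F$ is a product of rational linear forms. This is impossible, as $S$ is not a rational hyperplane. We conclude that $e=2$ and $\sigma=1/2+O(1/q)$.

\medskip\noindent\textit{Step 3: a quadric over each plane.}
Fix $o\in Y$, and use rational affine coordinates centered at $o$. Call a rational plane $\pi$ through $o$ \textit{admissible} if it contains exactly two lines of $\cC$ through $o$, and both are rational. The cone at $o$ is an irreducible quadric with $(1+o(1))q^{n-2}$ rational points. So for all but an $O(1/q)$ fraction of the rational lines $\ell$ through $o$, a $1/2+o(1)$ fraction of the rational planes through $\ell$ are admissible.

Let $\pi$ be admissible. Each rational line of $\cC_\pi$ that misses $o$ is determined by its intersections with the two lines through $o$. With $O(1)$ exceptions, one of these intersections is good, and it lies in $Y$ by \eqref{eq:mono}. Using \eqref{eq:mono} again, we obtain the following.
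\begin{itemize}
\item[$(*)$] Let $\ell\notin\cC$ be a rational line with $o\in\ell\subset\pi$. Then all but $O(1)$ of the points of $\ell$ that lie on a rational line of $\cC_\pi$ belong to $Y$.
\end{itemize}

The conic $\cC_\pi$ meets the pencil at $o$ in two distinct rational points. So it is either smooth or a pair of rational pencils. In the second case, $(*)$ puts all but $O(1)$ points of $\ell$ in $Y$. In the first case, we can parametrize its lines as
$$\lambda_0+s\lambda_1+s^2\lambda_2=0,\qquad s\in\PP^1,$$
where the $\lambda_i$ are affine linear functions on $\pi$ with $\lambda_0(o)=\lambda_2(o)=0$ and $\lambda_1(o)=1$. Put
$$B_\pi=\lambda_1,\qquad A_\pi=\lambda_0\lambda_2.$$
The substitution $w=s\lambda_2(x)$ shows that a rational point $x$ lies on a rational line of $\cC_\pi$ if and only if $w^2+B_\pi(x)w+A_\pi(x)$ has a root in $\F$. (If $\lambda_2(x)=0$, both statements hold.)

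The parametrization is unique up to scaling $s$ and replacing $s$ by $1/s$, and neither change affects $A_\pi$ or $B_\pi$. The construction also works over $k$, whenever $\cC_\pi$ is smooth and has two distinct lines through $o$. It uses rational operations on these two lines and is symmetric in them. Hence $A_\pi$ and $B_\pi$ are given by rational functions of $\pi$ that have bounded degree and are defined over $\F$.

\medskip\noindent\textit{Step 4: gluing.}
On a rational line $\ell\notin\cC$ through $o$, with coordinate $t$, the equation of Step 3 takes the form
$$w^2+(1+\beta t)w+\alpha t^2=0,\qquad\alpha\neq0.$$
This is an irreducible conic, and it has a rational point over $q/2+O(1)$ values $t\in\F$. Different pairs $(\alpha,\beta)$ give different quadratic extensions of $k(t)$. For odd $q$, this is because the discriminants are distinct squarefree polynomials with constant term $1$. For even $q$, the extension is $y^2+y=\sqrt\alpha\,t/(1+\beta t)$, and the sum of two distinct right hand sides is nonconstant with only simple poles. By Fact \ref{fa:LW} applied to the fiber product, two different equations are both solvable for $q/4+O(\sqrt q)$ values of $t$. So at least one of them is solvable for $3q/4+O(\sqrt q)$ values.

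The average of $|\ell\cap Y|$ over the rational lines through $o$ is $q/2+O(1)$. Hence at least a quarter of these lines satisfy $|\ell\cap Y|\leq0.7q$. If $\ell\notin\cC$ is such a line, then $(*)$ shows that all admissible planes through $\ell$ have smooth conics and give the same pair $(\alpha,\beta)$.

Consider the irreducible variety of triples $(\ell,\pi,\pi')$ with $o\in\ell\subseteq\pi\cap\pi'$. We have shown that $(A_\pi,B_\pi)$ and $(A_{\pi'},B_{\pi'})$ are defined and agree on $\ell$ for a positive proportion of its rational points. So this holds for a general triple. Thus $A_\pi(v)$ and $B_\pi(v)$ do not depend on $\pi$, and they define rational functions $A(v)$ and $B(v)$ over $\F$. The functions $A$ and $B-1$ are homogeneous of degrees $2$ and $1$. They have no pole on a general plane through $o$, so they are polynomials.

The polynomial $w^2+Bw+A$ is irreducible, since its restriction to a general line through $o$ is. Let $X$ be its shadow. All but an $O(1/q)$ fraction of the rational lines through $o$ lie in an admissible plane on which $(A,B)=(A_\pi,B_\pi)$. So $(*)$ gives $|X\setminus Y|=O(q^{n-1})$. Both $X$ and $Y$ have $(1/2+o(1))q^n$ points, and therefore they differ in $o(q^n)$ points.
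\end{proof}

\subsection{Proof of Theorem \ref{th:main}}\label{sec:proof}

We need one more property of a shadow $X$. The part of the quadric above a rational line $\ell$ is a conic that avoids the center of projection. If this conic contains a rational line, then $\ell\subseteq X$. If it is a pair of conjugate lines, then $|\ell\cap X|=1$. If it is smooth, then $|\ell\cap X|\leq q/2+2$, unless $q$ is even and $B|_\ell=0$, in which case $\ell\subseteq X$. So for large $q$, a line with at least $3/4$ of its points in $X$ is contained in $X$.

\begin{proof}[Proof of Theorem \ref{th:main}]
By increasing $C$, we may assume that $q$ is large. Extend $f$ by zero to $\Pi$. This changes its average over the whole space, and over each affine line, hyperplane and shadow, by $O(1/q)$. It is therefore enough to prove the projective form of the theorem.

A line that is not $\delta$-biased satisfies the conclusion with $X=\Pi$. By Lemma \ref{le:cover}, the remaining lines lie on irreducible hypersurfaces $S_i$ whose degrees $d_i$ add up to at most $Mq$. Let $K$ be the constant from Theorem \ref{th:hyp}. Discard those $S_i$ that contain fewer than $K\rho\,d_iq^{2n-5}$ rational lines. This loses at most $KM\rho q^{2n-4}$ lines.

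Of the remaining $S_i$, at most $Mq$ are rational hyperplanes. For these, let $X_i=S_i\cap\Pi$. The others have degree at least $q/K$, so there are at most $KM$ of them. For these, let $X_i$ be the set given by Proposition \ref{pr:measure}, which is $\Pi$ or a shadow. In all cases, the measure $\mu$ of $S_i$ is within $o(1)$ of the uniform measure on $X_i$.

Apply Lemma \ref{le:sample}(a) to $f$ and to the indicator of $X_i$. All but $O(d_iq^{2n-5})$ rational lines $\ell$ on $S_i$ satisfy $|\E_\ell f-\E_{X_i}f|\leq\delta$ and have at least $3/4$ of their points in $X_i$. Such lines are contained in $X_i$. The exceptions add up to $O(q^{2n-4})$, so we can take $\mathcal F$ to consist of $\Pi$ and the sets $X_i$.
\end{proof}

\subsection{Quadrics and Hermitian varieties}\label{sec:examples}

We finish with the examples from the introduction. The first shows that shadows cannot be omitted from our results.

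\begin{proposition}\label{pr:quadric}
For every $q$, there is a set $L$ of $\Omega(q^3)$ lines in $\F^3$, with at most $2(q+1)$ in each plane, such that $|P(L)|\leq(1/2+o(1))q^3$.
\end{proposition}

\begin{proof}
The quadric $w^2+x_0w+x_1x_2+x_3^2=0$ in $\PP^4$ is smooth in every characteristic. It contains $(q+1)(q^2+1)$ rational lines, with at most $2(q+1)$ in a hyperplane and at most two in a plane. Project these lines to $\PP^3$ by forgetting $w$, and discard the images that lie in $x_0=0$. The remaining images lie in a shadow.
\end{proof}

The second shows that, for $n=3$, the bound $C\rho q^2$ in Theorem \ref{th:main} is optimal up to the constant.

\begin{proposition}\label{pr:sharp}
Let $q$ be a prime or a square. There is a set $L$ of $\Omega(\rho q^2)$ lines in $\F^3$ with $|P(L)|\leq(1/2+o(1))q^3$, such that each plane contains $o(|L|/q)$ lines of $L$ and each quadric shadow contains $o(|L|)$ lines of $L$.
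\end{proposition}

\begin{proof}
For prime $q$, choose each line independently with probability $1/(2q^2)$. There are $q^{O(1)}$ planes and shadows, and a shadow contains $O(q^3)$ lines by Chebyshev's inequality. By the Chernoff bound, with high probability we get $(1/2+o(1))q^2$ lines, with $O(\log q)$ in each plane and $O(q)$ in each shadow.

For $q=r^2$, let $L$ consist of the lines on the disjoint Hermitian surfaces $x_1^{r+1}+x_2^{r+1}+x_3^{r+1}=c$, for $\lfloor r/2\rfloor$ nonzero values $c\in\mathbb F_r$. We use the following facts from \cite[Chapter 19]{Hirschfeld}. Each surface has $(1+o(1))r^5$ points and $(1+o(1))r^4$ lines, with at most $r+1$ lines in a plane. In suitable Pl\"ucker coordinates, its lines are the $\mathbb F_r$-points of the Klein quadric.

So $|L|=\Theta(r^5)$, the union has the required size, and a plane contains $O(r^2)$ lines of $L$. By the discussion in Section \ref{sec:proof}, a line contained in a given shadow either has a singular conic above it or lies in the plane $B=0$. These lines lie in a proper subvariety of the Klein quadric of bounded degree. Hence each surface has $O(r^3)$ of them, and the shadow contains $O(r^4)$ lines of $L$.
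\end{proof}

\end{document}
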